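\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{dummy}{dummy}[section]
\newtheorem{lemma}[dummy]{Lemma}
\newtheorem{theorem}[dummy]{Theorem}
\newtheorem{corollary}[dummy]{Corollary}
\newtheorem{proposition}[dummy]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[dummy]{Definition}
\newtheorem{convention}[dummy]{Convention}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Jb}{\overline{J}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\Aug}{\mathit{Aug}}
\newcommand{\gr}{\operatorname{gr}}

\begin{document}
\title[Compactified Jacobians via augmentations]{Compactified Jacobians via augmentations of Legendrian knots}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
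Given a unibranch plane curve singularity, we prove that its compactified Jacobian is homotopy equivalent to the augmentation variety of its Legendrian link. This provides, for every such singularity, the comparison of spaces behind the $P=W$ proposal of Shende, Treumann and Zaslow. It follows that the lowest row of the Khovanov--Rozansky homology of any algebraic knot is the cohomology of the compactified Jacobian, with the $q$-grading determined by the action of an ample class. The proof uses harmonic maps that follow the front of a Legendrian surface.
\end{abstract}

\maketitle

{\small \tableofcontents}

\section{Introduction}

Augmentations of the Legendrian contact homology DGA are closely tied to constructible sheaves of microlocal rank one. For Legendrian knots the two form equivalent categories \cite{NRSSZ}, and for Legendrian surfaces Rutherford and Sullivan \cite{RS} build a sheaf from any augmentation. Much less is known about the topology of the resulting moduli spaces. When Shende, Treumann and Zaslow introduced these spaces \cite{STZ}, they observed that, for the link of a plane curve singularity, a weighted Euler characteristic of the moduli space matches one of the compactified Jacobian. They proposed that this reflects a $P=W$ correspondence between the two spaces. The main result of this article is that, for a singularity with one branch, the two spaces have the same homotopy type.

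Let $C\subset(\C^2,0)$ be a singular unibranch curve germ with delta invariant $\delta$. Its link $K$ is the closure of a positive braid $\beta$. Let $\Lambda\subset J^1\R$ be the Legendrian rainbow closure of $\beta$, and let $\Aug(\Lambda)$ be its variety of complex augmentations, defined with one base point. This is a smooth affine variety of dimension $2\delta$. On the other hand, let $\widehat C$ be a rational projective curve whose only singularity is $C$. Its compactified Jacobian $\Jb$ parametrizes torsion-free sheaves of rank one and degree zero. This is a singular projective variety of dimension $\delta$. Up to homeomorphism it depends only on $C$ \cite{Be}, and it is the affine Springer fiber associated with $C$.

\begin{theorem}\label{thm:main}
For every unibranch plane curve singularity, $\Jb$ and $\Aug(\Lambda)$ are homotopy equivalent.
\end{theorem}

Cohomology is taken with rational coefficients. Let $\Theta\in H^2(\Jb)$ be an ample class; it is unique up to scale. Decompose $H^*(\Jb)$ into Jordan strings $v,\Theta v,\dots,\Theta^iv$ with $v$ homogeneous, and put
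\begin{equation}\label{eq:L}
L_C(q,t)=\sum_{\text{strings}}t^{\deg v}q^{-2i}\bigl(1+q^4t^2+\dots+(q^4t^2)^i\bigr).
\end{equation}
Thus $t$ records the cohomological degree and $q$ records the Lefschetz filtration. We grade reduced Khovanov--Rozansky HOMFLY-PT homology as in \cite{DGR}, so that the positive trefoil has Poincar\'e polynomial $a^2q^{-2}+a^2q^2t^2+a^4t^3$. The lowest power of $a$ that occurs for $K$ is $a^{2\delta}$, and we write $\mathit{KR}_K(q,t)$ for its coefficient.

\begin{theorem}\label{thm:KR}
For every unibranch plane curve singularity,
\[
\mathit{KR}_K(q,t)=\sum_{j,k}\dim\gr^W_{2k}H^j(\Aug(\Lambda))\,q^{2k-2\delta}t^j=L_C(q,t).
\]
In particular, $\mathit{KR}_K(1,t)$ is the Poincar\'e polynomial of $\Jb$.
\end{theorem}

The first equality combines known results; the second is new. We record two consequences.

\begin{corollary}\label{cor:top}
The homotopy type of $\Jb$ depends only on the knot $K$.
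\end{corollary}

Let $C^{[\ell]}$ be the Hilbert scheme of length $\ell$ subschemes of $C$ supported at the singular point, and let $P_t$ denote the Poincar\'e polynomial. In the lowest $a$-degree, and with ordinary in place of virtual Poincar\'e polynomials, the conjecture of Oblomkov, Rasmussen and Shende \cite{ORS} reads
\begin{equation}\label{eq:ORS}
\mathit{KR}_K(q,t)=q^{-2\delta}(1-q^2)\sum_{\ell\ge0}q^{2\ell}P_t(C^{[\ell]}).
\end{equation}

\begin{corollary}\label{cor:ORS}
Both sides of \eqref{eq:ORS} are Laurent polynomials, and they always agree at $q=1$. The full identity is equivalent to
\[
\dim\gr^P_kH^j(\Jb)=\dim\gr^W_{2k}H^j(\Aug(\Lambda))\quad\text{for all }j,k,
\]
where $P$ is the perverse filtration. It holds in each of the following cases.
\begin{enumerate}
\item $\Jb$ has no odd cohomology, for instance because it is paved by affine spaces.
\item The Lefschetz filtration of $H^*(\Jb)$ is opposite to $P$.
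\end{enumerate}
\end{corollary}

Maulik and Yun \cite{MY} conjectured that (2) always holds, and a proof has been announced by Yuan \cite{Yu}. Granting that result, \eqref{eq:ORS} holds for all algebraic knots. We neither prove nor use it.

\subsection{Overview and organization}

The equivalence is assembled as follows:
\[
\framebox{$\begin{array}{c}\text{Points of}\\ \Aug(\Lambda)\end{array}$}=
\framebox{$\begin{array}{c}\text{Galleries}\\ \text{of flags}\end{array}$}\rightleftarrows
\framebox{$\begin{array}{c}\text{Harmonic}\\ \text{maps}\end{array}$}\rightleftarrows
\framebox{$\begin{array}{c}\text{Higgs}\\ \text{fields}\end{array}$}\rightleftarrows
\framebox{$\begin{array}{c}\text{Points}\\ \text{of }\Jb\end{array}$}
\]
In Section \ref{sec:front} we study the Legendrian surface with front $z=\operatorname{Re}\int y\,dx$, the integral being taken along $C$. Augmentations of $\Lambda$ become configurations of flags, called galleries, attached to the regions of this front. Section \ref{sec:norms} collects facts on harmonic maps from a disk to the space of Hermitian norms.

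Section \ref{sec:core} contains the main estimates. A gallery and a large number $R$ determine a family of norms over the disk, in which a vector belonging to a sheet of height $z$ has length $e^{Rz}$. We show that the harmonic map with these boundary values has spectral curve close to $C$. Conversely, every harmonic map with spectral curve close to $C$ is, near the origin, approximately of this form. In Section \ref{sec:Jac} we show that $\Jb$ classifies Higgs fields with spectral curve close to $C$, up to homotopy. The results stated above are proved in Section \ref{sec:proofs}.

\subsection{Related works}

For torus knots, Theorem \ref{thm:main} is explained in the introduction of \cite{STZ}. There $\Aug(\Lambda)$ is a wild character variety, and the corresponding Hitchin system on $\mathbb P^1$ retracts to its central fiber. See \cite{BBMY} for homogeneous affine Springer fibers of other groups, and \cite{Tr} for general conjectures relating affine Springer fibers to braids. The argument for torus knots depends on the $\C^*$-symmetry of the curve $y^n=x^m$, which a general germ lacks. We replace the global Hitchin system by Donaldson's Dirichlet problem on a disk \cite{Do}.

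At $t=-1$, identity \eqref{eq:ORS} is part of Maulik's theorem \cite{Mau}. The link between Hilbert schemes and the perverse filtration is due to \cite{MY,MS}. Earlier comparisons with Khovanov--Rozansky homology treat special families, such as torus knots \cite{ORS,Me2,Ma} and certain of their cables \cite{GMO,CGHM}. Point counts of $\Jb$ are determined by $K$ \cite{KT}, and affine pavings are known in a number of cases \cite{Pi,GMO}.

The idea that rescaled harmonic maps converge to maps into a building with differential $\operatorname{Re}(y\,dx)$ is due to Katzarkov, Noll, Pandit and Simpson \cite{KNPS}. The local estimate that we need in this direction was proved by Mochizuki \cite{Mo}. Our model norms are a metric version of the rule in \cite{RS} that assigns to a point of the front space the span of the sheets below it.

\section{A Legendrian surface and its galleries}\label{sec:front}

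In Section \ref{sec:sheets} we describe the front determined by $C$. In Section \ref{sec:gal} we identify $\Aug(\Lambda)$ with a space of galleries, and in Section \ref{sec:approx} we show how to correct an approximate gallery.

\subsection{The front}\label{sec:sheets}

Write $C$ as the zero set of an irreducible Weierstrass polynomial $f=y^n+a_1(x)y^{n-1}+\dots+a_n(x)$, with Puiseux parametrization $x=s^n$, $y=y(s)$. Put $D_r=\{|x|\le r\}$. Fix $r_0$ so small that $f$ is defined near $D_{r_0}$ and has distinct roots there for $x\ne0$. Let $w(s)=\int_0^sy\,dx$.

The $1$-jets of the $n$ branches of $\operatorname{Re}w$ form an embedded Legendrian surface in $J^1(D_{r_0}\setminus0)$. Denote the heights of its sheets by $z_1\le\dots\le z_n$, and put
\[
z=(z_1,\dots,z_n),\qquad Z_k=z_1+\dots+z_k.
\]
These functions are Lipschitz on $D_{r_0}$ and vanish at $0$. A piecewise smooth path is {\bf rising} if every difference $z_{k+1}-z_k$ is positive and has positive derivative along it.

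\begin{lemma}\label{lem:front}
After multiplying $y$ by a generic number of modulus one and decreasing $r_0$, the crossing locus in $D_{r_0}\setminus0$ consists of disjoint arcs $\Gamma_j=\{re^{i\phi_j(r)}\}$, $j\in\Z/m$, with $\phi_j$ real analytic in $r^{1/n}$. Let $\Sigma_j$ be the open sector between $\Gamma_j$ and $\Gamma_{j+1}$, and let $x_j(r)$ be the midpoint of $\Sigma_j\cap\partial D_r$. Then there is $\lambda\in(0,1)$ such that the following hold.
\begin{enumerate}
\item Along $\Gamma_j$ we have $z_k=z_{k+1}$ exactly for $k$ in a set $K_j$ containing no two consecutive integers, and these sheets cross transversally.
\item Every $x\in\Sigma_j$ is the endpoint of a rising path in $D_{|x|}$ emanating from $0$.
\item For $r\le r_0$, every $x\in\Sigma_j\cap D_{\lambda r}$ is joined to $x_j(r)$ by a rising path in $D_r$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $x=\varrho^ne^{i\phi}$. For two branches $w',w''$ we have $\operatorname{Re}(w'-w'')=\varrho^pg(\varrho,\phi)$. Here $p>0$, $g$ is real analytic, and $g(0,\phi)$ is a nonzero multiple of $\cos(p\phi/n+\mathrm{const})$. The zeros of this cosine are simple. So on a compact interval of values of $\phi$, for small $\varrho$,
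\begin{equation}\label{eq:factor}
\operatorname{Re}(w'-w'')=\varrho^p\cdot(\text{analytic unit})\cdot\prod_i(\phi-\vartheta_i(\varrho))
\end{equation}
with $\vartheta_i$ analytic. Two such functions either coincide or differ for all small $\varrho>0$. This gives the arcs and the transversality.

Three sheets can meet only along an entire arc, and on that arc the ratio $(w'-w'')/(w'-w''')$ is real. This ratio is not a real constant. [If it were, the constant would differ from $0$ and $1$. For each exponent occurring in $w$, the three corresponding roots of unity would then be collinear, hence equal. This would give $w'=w''$.] So the ratio is real only along finitely many arc germs. On each of them $\operatorname{Re}(c(w'-w''))$ vanishes identically for at most two unit numbers $c$. This proves (1).

Parametrize $\Sigma_j$ by $\phi=(1-\tau)\phi_j+\tau\phi_{j+1}$ with $0<\tau<1$. Each factor $|\phi-\vartheta_i|$ has the form $(1-\tau)b_0(\varrho)+\tau b_1(\varrho)$, with $b_0,b_1\ge0$ analytic. A nonnegative analytic function satisfies $b'\ge-\mathrm{const}\cdot b$ for small $\varrho\geq0$. Hence \eqref{eq:factor} gives
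\[
\varrho\,\partial_\varrho\log(z_{k+1}-z_k)\ge\tfrac12
\]
for small $\varrho$, uniformly in $\tau$. Paths with $\tau$ constant are therefore rising, which is (2).

When $\tau$ moves toward $\frac12$ at unit speed, the logarithm of each factor $|\phi-\vartheta_i|$ decreases at rate at most $2$, and that of the unit changes at a bounded rate. So a path remains rising if $\tau$ moves toward $\frac12$ with $|d\tau/d\log\varrho|$ below a fixed positive constant. This proves (3).
\end{proof}

\subsection{Galleries and augmentations}\label{sec:gal}

\begin{definition}
A {\bf gallery} is a tuple $\sigma=(\sigma^j)_{j\in\Z/m}$ of complete flags in $\C^n$ such that $\sigma^{j-1}_k=\sigma^j_k$ if and only if $k\notin K_j$. Here $\dim\sigma^j_k=k$. Let $X$ be the variety of galleries.
\end{definition}

A gallery describes a sheaf of microlocal rank one for our surface: the stalk above $\Sigma_j$, between sheets $k$ and $k+1$, is $\sigma^j_k$. The following is standard, cf.\ \cite{STZ,CGGS}.

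\begin{proposition}\label{prop:aug}
The variety $X$ is smooth, and $X\cong PGL_n\times\Aug(\Lambda)$ equivariantly.
\end{proposition}

\begin{proof}
Consider a loop of $n$ distinct complex numbers whose pairwise differences have arguments with positive derivative. The crossings of their real parts spell a cyclic positive braid word. Deforming through such loops changes the word by braid relations, and this does not change the associated variety of flags.

On a small circle the branches of $y$ spell a positive braid $\beta$ with closure $K$, while the branches of $w$ spell the word defining $X$. Corresponding coefficients of $w$ and $xy$ differ by positive factors, so we may deform $w$ linearly to $xy$. Now let the factor $x$ make almost all of its turn during a short interval. The word becomes $\beta\Delta^2$, where $\Delta$ is the half twist.

Thus $X$ parametrizes chains of flags of type $\beta$, together with a flag opposite to both ends of the chain. Normalize this flag and the first flag of the chain. We obtain $X=PGL_n\times_TY$, where $T\subset PGL_n$ is the diagonal torus and $Y\subset\C^{|\beta|}$ is the open set on which the leading principal minors of the path matrix of $\beta$ are nonzero. The variety $Y$ is the augmentation variety of $\Lambda$ with a base point at each of the $n$ right cusps \cite{Ka,CGGS,GSW}. Since $\beta$ permutes its strands cyclically, $T$ acts simply transitively on the values at $n-1$ of the base points. Hence $Y\cong T\times\Aug(\Lambda)$.
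\end{proof}

\subsection{Approximate galleries}\label{sec:approx}

Fix a Hermitian norm on $\C^n$. For $k$-planes $E,E'$, let $\angle(E,E')$ be the sine of the angle between the lines $\wedge^kE$ and $\wedge^kE'$. For any tuple of flags $F=(F^j)$ put
\[
\epsilon(F)=\max_{j,\ k\notin K_j}\angle(F^{j-1}_k,F^j_k),\qquad
\kappa(F)=\min_{j,\ k\in K_j}\angle(F^{j-1}_k,F^j_k),
\]
where an empty maximum is $0$, and put $\nu=-\log\kappa$. Then $X=\{\epsilon=0,\ \kappa>0\}$.

\begin{lemma}\label{lem:retract}
\begin{enumerate}
\item For some $N\ge1$, there is a continuous $U(n)$-equivariant retraction of $\{\kappa>0,\ \epsilon\le(\kappa/N)^N\}$ onto $X$ that moves each $F$ by at most $N\epsilon(F)^{1/N}$.
\item For large $L$, the space $S_L=\{\sigma\in X:\nu(\sigma)\le L\}/U(n)$ is a compact polyhedron, and $S_L\to\Aug(\Lambda)$ is a homotopy equivalence.
\end{enumerate}
\end{lemma}

\begin{proof}
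We use the \L ojasiewicz inequality and semialgebraic triviality \cite{BCR}. Embed the product of flag manifolds equivariantly and algebraically in a Euclidean space. Since $X$ is smooth and open in $\{\epsilon=0\}$, nearest point projection to $\{\epsilon=0\}$ is a continuous retraction onto $X$ on an invariant open semialgebraic neighborhood of $X$. On the compact complement of this neighborhood, $\epsilon=0$ implies $\kappa=0$. So there a power of $\kappa$ is bounded by a multiple of $\epsilon$. Likewise a power of the distance to $\{\epsilon=0\}$ is bounded by a multiple of $\epsilon$. This proves (1).

The function $1/\kappa$ is proper and semialgebraic on $X/U(n)$, so its large sublevel sets are deformation retracts. Finally $X/U(n)\to\Aug(\Lambda)$ is a bundle with contractible fiber, by Proposition \ref{prop:aug}.
\end{proof}

\section{Norms and harmonic maps}\label{sec:norms}

Section \ref{sec:cones} is linear algebra. In Section \ref{sec:harm} we state the analytic results that we quote, and in Section \ref{sec:fam} we put them in families.

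\subsection{Cones}\label{sec:cones}

Let $\NN$ be the space of Hermitian norms on $\C^n$. For $h_*,h\in\NN$, let $\mu(h_*,h)=(\mu_1\le\dots\le\mu_n)$ be the logarithms of the singular values of $h$ relative to $h_*$. The distance $d(h_*,h)=|\mu(h_*,h)|$ makes $\NN$ a complete simply connected manifold of nonpositive curvature, and $\mu$ is $1$-Lipschitz in each variable.

Fix a base norm $h_*$, and use it to measure angles. For a $k$-plane $E$, let $|E|_h$ be the $h$-length of an $h_*$-unit vector in $\wedge^kE$. Given a flag $F$ and $t=(t_1\le\dots\le t_n)$, take an $h_*$-orthonormal basis $e_i$ with $F_k=\langle e_1,\dots,e_k\rangle$. Let $c(F,t)=c(h_*;F,t)$ be the norm for which the $e_i$ are orthogonal of length $e^{t_i}$. It depends only on those $F_k$ with $t_k<t_{k+1}$, and $t\mapsto c(F,t)$ is isometric.

\begin{lemma}\label{lem:cones}
\begin{enumerate}
\item $d(c(h_*;F,t),c(h_*';F,t))\le d(h_*,h_*')$.
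\item If $d(c(F,t),c(F',t))\le\eta$, then $\angle(F_k,F'_k)\le e^{n\eta-(t_{k+1}-t_k)}$.
\item Suppose that $|\mu(h_*,h)-t|\le\eta$, and that $\bigl|\log|F_k|_h-(t_1+\dots+t_k)\bigr|\le\eta$ for all $k$. Then $d(h,c(F,t))=O(\eta+1)$, with a constant depending only on $n$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The two base norms differ by a matrix preserving $F$. So the geodesic rays $a\mapsto c(h_*;F,at)$ and $a\mapsto c(h'_*;F,at)$ stay at bounded distance. That distance is convex in $a$, hence nonincreasing.

(2) A unit vector of $\wedge^kF'_k$ has length at most $e^{n\eta+t_1+\dots+t_k}$ for $c(F,t)$. Its component orthogonal to $\wedge^kF_k$ has length at least $\angle(F_k,F_k')\,e^{t_1+\dots+t_{k-1}+t_{k+1}}$.

(3) In the basis $e_i$, write $|v|_h=|Gv|_{h_*}$ with $G$ upper triangular and $G_{ii}>0$. Since $|F_k|_h=G_{11}\cdots G_{kk}$, we have $|\log G_{ii}-t_i|\le2\eta$. For $i\le j$, the minor with rows $i,j+1,\dots,n$ and columns $j,\dots,n$ equals $G_{ij}G_{j+1,j+1}\cdots G_{nn}$. Its modulus is at most $e^{\mu_j+\dots+\mu_n}$, so $|G_{ij}|\le e^{t_j+O(\eta)}$. Hence $G\cdot\operatorname{diag}(e^{-t_i})$ and its inverse have norm $e^{O(\eta+1)}$.
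\end{proof}

\subsection{Harmonic maps and Higgs fields}\label{sec:harm}

A smooth map $h$ from a disk to $\NN$ is a metric on the trivial bundle. Write the trivial connection as $\nabla-\Psi$, with $\nabla$ unitary and $\Psi$ a self-adjoint $1$-form. Given a {\bf scale} $R>0$, define $A$ by
\[
\Psi=\tfrac R2\,(A\,dx+A^*d\bar x).
\]
Then $h$ is harmonic if and only if $A$ is holomorphic for $\nabla^{0,1}$ \cite{Si}. We call $A$ the {\bf Higgs field} of $h$. For example, if $h$ is diagonal with $\log|e_i|=R\operatorname{Re}\int y_i\,dx$, then $A=\operatorname{diag}(y_i)$. We use the following results.

\begin{itemize}
\item[(H1)] A continuous map $\partial D_r\to\NN$ has a unique harmonic extension \cite{Ha}. The distance between two harmonic maps is subharmonic, so the extension depends continuously on its boundary values. On a smaller disk, $|dh|$ is bounded by a constant times the diameter of the image \cite{Ch}.

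\item[(H2)] Let $A$ be a holomorphic matrix defined near $D_r$, and prescribe a smooth metric along $\partial D_r$. There is a unique extension of the metric for which $\nabla-\Psi$ is flat, where $\nabla$ is the Chern connection \cite{Do}; see also \cite{LM}. Parallel transport to $0$ turns this metric into a harmonic map with Higgs field $A$.

\item[(H3)] Let $h_R$ be harmonic maps on an open disk, with Higgs fields $A_R$ at scale $R\to\infty$. Suppose that $\det(y-A_R)$ converges locally uniformly. Then $|A_R|$ is locally uniformly bounded. On compact sets where the limit polynomial has distinct roots, the eigenprojections $\pi_i$ of $A_R$ satisfy $|\pi_i-\pi_i^*|+|\nabla\pi_i|\to0$ uniformly. These are Simpson's estimate \cite{Si} and Mochizuki's asymptotic decoupling \cite[Section 2]{Mo}.
\end{itemize}

The linearization of the equation in (H2) is a Laplacian plus a nonnegative term, and is invertible under Dirichlet conditions. So the solution depends continuously on the data.

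Let $h$ be harmonic, let $v_1,\dots,v_n$ be a constant basis, and put $u_k=\log|v_1\wedge\dots\wedge v_k|_h$. In the orthonormal frame produced by the Gram--Schmidt process,
\begin{equation}\label{eq:Iwasawa}
\Psi_{kk}=d(u_k-u_{k-1}),\qquad \Delta u_k=2\sum_{i\le k<j}|\Psi_{ij}|^2.
\end{equation}
[Along the geodesic with inner products $\langle e^{2aB}\cdot,\cdot\rangle$, the first two derivatives of $\log|v|$ at $a=0$, for a unit vector $v$, are $\langle Bv,v\rangle$ and $2(|Bv|^2-\langle Bv,v\rangle^2)$. Apply this in $\wedge^k\C^n$ and use harmonicity.] In particular, $u_k$ is subharmonic.

\subsection{Families}\label{sec:fam}

Let $V$ be a rank $n$ vector bundle over a compact polyhedron $S$. We consider three kinds of data, each depending continuously on $p\in S$.
\begin{itemize}
\item A {\bf harmonic family} consists of harmonic maps from a disk to the norms on $V_p$.
\item A {\bf Higgs family} consists of holomorphic maps from a disk to $\operatorname{End}V_p$. Isomorphisms are continuous families of holomorphic gauge transformations.
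\item A {\bf gallery family} consists of galleries in $V_p$, together with base norms $h_*$.
\end{itemize}
A gallery family has a {\bf classifying map} $S\to X/U(n)\to\Aug(\Lambda)$, and the composite does not depend on $h_*$. We identify a family with its twist by a Hermitian line bundle on $S$. A homotopy is a family over $S\times[0,1]$ whose ends are isomorphic to the given ones.

\begin{lemma}\label{lem:families}
Fix $R$. The following hold after any shrinking of the disk.
\begin{enumerate}
\item A harmonic family has an underlying Higgs family, unique up to isomorphism. Every Higgs family arises in this way.
\item Suppose that the Higgs families of two harmonic families are joined by a homotopy. Then the harmonic families are joined by a homotopy in which the same characteristic polynomials occur.
\end{enumerate}
\end{lemma}

\begin{proof}
Locally on $S$, the operators $\nabla^{0,1}$ admit continuously varying holomorphic frames equal to the identity at $0$. Two such frames differ by a holomorphic $g(x)$ with $g(0)=1$. The group of these is contracted by $g(x)\mapsto g(\tau x)$, so frames exist over all of $S$. Conversely, apply (H2) with a boundary metric that is constant in $x$. This proves (1).

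For (2), choose such constant boundary metrics along the given homotopy. At each end, interpolate linearly to the boundary metric of the given harmonic family. Then apply (H2).
\end{proof}

\begin{convention}
From now on a family means a sequence of families indexed by the scale $R=1,2,\dots$, and we omit the index. The parameter space may depend on $R$, but the disk may not. All estimates are uniform in the parameter, and all assertions are made for large $R$. To prove a uniform estimate, it suffices to prove it along an arbitrary sequence of parameter values.

A harmonic or Higgs family {\bf converges to $C$} if $\det(y-A)\to f$ uniformly on compact subsets of the open disk.
\end{convention}

\section{Galleries and harmonic maps}\label{sec:core}

In Section \ref{sec:togal} we construct galleries from harmonic maps that converge to $C$, and in Section \ref{sec:toharm} we reverse the construction. Both directions are expressed through one definition.

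\begin{definition}
The {\bf model} of a gallery family $(\sigma,h_*)$ is the map
\[
M_\sigma(x)=c(h_*;\sigma^j,Rz(x)),\qquad x\in\overline\Sigma_j.
\]
A harmonic family $h$ on the same bundle {\bf follows} $\sigma$ on $D_\rho$ if $\nu(\sigma)=o(R)$ and $d(h,M_\sigma)=o(R)$ uniformly on $D_\rho$.
\end{definition}

The two formulas for $M_\sigma$ agree along $\Gamma_j$, because there they do not involve the subspaces with index in $K_j$. So $M_\sigma$ is Lipschitz with constant $O(R)$.

\subsection{From harmonic maps to galleries}\label{sec:togal}

The next lemma is a weak form of the WKB estimate in \cite{Mo}.

\begin{lemma}\label{lem:WKB}
Let $h$ be a harmonic family converging to $C$. If there is a rising path from $x$ to $x'$ in the open disk, then
\[
\mu(h(x),h(x'))=R(z(x')-z(x))+o(R).
\]
Moreover, $\mu(h(0),h(x))=Rz(x)+o(R)$ uniformly on compact sets.
\end{lemma}

\begin{proof}
Along the path choose unit eigenvectors of $A$, each parallel for the projection of $\nabla$ to its own line. By (H3) this frame is orthonormal up to $o(1)$, and in it the constant sections satisfy
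\[
\dot v=R\bigl(\operatorname{diag}(\dot z_1,\dots,\dot z_n)+o(1)\bigr)v.
\]
Pass to $\wedge^k$. Since the path is rising, the diagonal entry $\xi=\dot z_{n-k+1}+\dots+\dot z_n$ exceeds all the others by a fixed positive amount. Every solution grows at rate at most $R(\xi+o(1))$. The cone on which the corresponding coordinate is at least as large as the norm of the remaining ones is forward invariant. In this cone, that coordinate grows at rate $R(\xi+o(1))$. So the sum of the $k$ largest entries of $\mu$ is $R\int\xi+o(R)$, which proves the first claim.

By (H3), $h$ is $O(R)$-Lipschitz on compact sets, including near $0$. Apply the first claim to the path in Lemma \ref{lem:front}(2), starting arbitrarily close to $0$. This gives the second claim on a dense set, and the Lipschitz bound makes it uniform.
\end{proof}

\begin{proposition}\label{prop:exist}
A harmonic family converging to $C$ follows some gallery family on some disk $D_\rho$.
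\end{proposition}

\begin{proof}
Put $h_*=h(0)$, and fix $D_r$ in the interior of the domain. Let $F^j_k$ be spanned by the $k$ smallest singular directions of $h(x_j(r))$ relative to $h_*$. By Lemma \ref{lem:WKB} the singular values are distinct, so the flags $F^j$ depend continuously on the parameter.

\medskip
\noindent{\bf Step 1.} We claim that
\begin{equation}\label{eq:close}
d\bigl(h(x),c(F^j,Rz(x))\bigr)=o(R)\quad\text{uniformly on }\overline\Sigma_j\cap D_{\lambda r}.
\end{equation}
By the Lipschitz bounds, it suffices to treat a fixed $x\in\Sigma_j\cap D_{\lambda r}$. Put $x'=x_j(r)$, so that $\log|F^j_k|_{h(x')}=RZ_k(x')+o(R)$. By Lemmas \ref{lem:front}(3) and \ref{lem:WKB}, the logarithm of the length of any nonzero $k$-vector increases by at least $R(Z_k(x')-Z_k(x))-o(R)$ from $x$ to $x'$. Therefore
\[
\log|F^j_k|_{h(x)}\le RZ_k(x)+o(R).
\]
The opposite inequality holds because $\mu(h_*,h(x))=Rz(x)+o(R)$. Lemma \ref{lem:cones}(3) now gives \eqref{eq:close}.

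\medskip
\noindent{\bf Step 2.} Apply \eqref{eq:close} for both $j-1$ and $j$ at the point of $\Gamma_j$ with $|x|=\lambda r$. For $k\notin K_j$ we have $z_k<z_{k+1}$ there. So Lemma \ref{lem:cones}(2) gives $\epsilon(F)\le e^{-\eta_0R}$ for some $\eta_0>0$.

\medskip
\noindent{\bf Step 3.} We claim that $\nu(F)=o(R)$. Otherwise there are $j$, $k\in K_j$ and $\eta>0$ such that $\angle(F^{j-1}_k,F^j_k)\le e^{-\eta R}$ along a subsequence. Choose unit vectors $v'\in\wedge^kF^{j-1}_k$ and $v\in\wedge^kF^j_k$ with $|v-v'|_{h_*}\le2e^{-\eta R}$.

Work on a disk inside $D_{\lambda r}$ so small that $2n\max_i|z_i|<\eta$ on it. There $|v-v'|_{h(x)}$ is exponentially smaller than $|v'|_{h(x)}$. By \eqref{eq:close}, the functions $R^{-1}\log|v|_{h(x)}$ then converge uniformly to $Z_k$ on both sides of $\Gamma_j$. They are subharmonic by \eqref{eq:Iwasawa}, so $Z_k$ is subharmonic near a point of $\Gamma_j$. But near such a point $Z_k$ is the minimum of two harmonic functions whose graphs cross transversally. This violates the sub-mean value inequality.

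\medskip
\noindent{\bf Step 4.} By Steps 2 and 3, Lemma \ref{lem:retract}(1) applies to $F$. It produces a gallery family $\sigma$ within distance $e^{-\eta_1R}$ of $F$, for some $\eta_1>0$. In particular $\nu(\sigma)=o(R)$.

Write $\sigma^j=UF^j$ with $U=1+O(e^{-\eta_1R})$ unitary. Choose $\rho\le\lambda r$ such that $z_n-z_1\le\eta_1/2$ on $D_\rho$. For $x\in D_\rho$, the operator $U-1$ is still exponentially small in the norm $c(F^j,Rz(x))$. So \eqref{eq:close} holds on $D_\rho$ with $\sigma$ in place of $F$.
\end{proof}

\begin{proposition}\label{prop:unique}
If a harmonic family follows two gallery families, then their classifying maps to $\Aug(\Lambda)$ are homotopic.
\end{proposition}

\begin{proof}
Both base norms are within $o(R)$ of $h(0)$. Replacing them by $h(0)$ changes $\nu$ by $o(R)$, and changes the models by $o(R)$ by Lemma \ref{lem:cones}(1). Now apply Lemma \ref{lem:cones}(2) at one point of each sector. It shows that the two galleries are exponentially close. Join them by the shortest geodesic in the product of flag manifolds. Along it $\epsilon$ is exponentially small and $\nu=o(R)$, so Lemma \ref{lem:retract}(1) retracts it into $X$.
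\end{proof}

\subsection{From galleries to harmonic maps}\label{sec:toharm}

\begin{proposition}\label{prop:Dirichlet}
Let $\sigma$ be a gallery family with $\nu(\sigma)=o(R)$. Let $h$ be a harmonic family on $D_\rho$, with continuous boundary values within $o(R)$ of $M_\sigma$. Then $h$ follows $\sigma$ on $D_\rho$ and converges to $C$.
\end{proposition}

\begin{proof}
\noindent{\bf Step 1.} Near each nonzero point, $M_\sigma$ is within $o(R)$ of a harmonic map $H$ that is diagonal in a constant basis $v_i$, with $\log|v_i|_H=R\zeta_i$. Here $\zeta_1,\dots,\zeta_n$ are the local branches of $\operatorname{Re}w$.

Inside a sector we can take $H=M_\sigma$. Near a point of $\Gamma_j$, start with an orthonormal basis $v_i$ adapted to $\sigma^{j-1}$. For each $k\in K_j$, replace $v_{k+1}$ by a unit vector in $\langle v_k,v_{k+1}\rangle\cap\sigma^j_k$. The new basis is still adapted to $\sigma^{j-1}$. It becomes adapted to $\sigma^j$ when $v_k$ and $v_{k+1}$ are exchanged for all $k\in K_j$, and the sheets undergo the same exchanges across $\Gamma_j$. So if $h_*'$ is the norm making this basis orthonormal, the model with base norm $h'_*$ is diagonal and harmonic near our point. Since $d(h_*,h_*')=O(\nu(\sigma)+1)$, Lemma \ref{lem:cones}(1) finishes this step.

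\medskip
\noindent{\bf Step 2.} We show that $g_R=R^{-1}d(h,M_\sigma)$ tends to $0$ uniformly. By the maximum principle we may assume for this purpose that $h=M_\sigma$ on $\partial D_\rho$.

For $x_0\in\partial D_\rho$, the subharmonic function $d(h(x),M_\sigma(x_0))$ is at most $O(R)$ times the Poisson integral of $|\cdot-x_0|$. Together with the interior gradient bound in (H1), this shows that the $g_R$ are bounded and equicontinuous on $D_\rho$. Let $g$ be a uniform limit of a subsequence. By Step 1, away from $0$ it is locally a uniform limit of the subharmonic functions $R^{-1}d(h,H)$. So $g\ge0$ is continuous, vanishes on $\partial D_\rho$, and is subharmonic away from $0$. The maximum principle, applied to $g+\eta\log(|x|/\rho)$ for all $\eta>0$, gives $g=0$.

\medskip
\noindent{\bf Step 3.} Work on a small disk as in Step 1, and use the basis $v_i$ in \eqref{eq:Iwasawa}. By Step 2, the subharmonic functions
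\[
\widetilde u_k=u_k-R(\zeta_1+\dots+\zeta_k)
\]
are $o(R)$. Integration against a cutoff function, and the Caccioppoli inequality, give
\[
\int\Delta\widetilde u_k=o(R),\qquad\int|d\widetilde u_k|^2=o(R^2)
\]
on a smaller disk. By \eqref{eq:Iwasawa}, in the Gram--Schmidt frame $R^{-1}\Psi$ converges in $L^2$ to $\operatorname{diag}(d\zeta_i)$. Hence $A$ converges in $L^2$ to the diagonal matrix of roots of $f$.

By (H1), $|A|$ is locally bounded. So the coefficients of $\det(y-A)$ converge to those of $f$ in $L^1_{\mathrm{loc}}$ of the punctured disk. They are holomorphic on the whole open disk, and therefore converge there locally uniformly.
\end{proof}

\section{Higgs fields and the compactified Jacobian}\label{sec:Jac}

In this section we use the spectral correspondence to classify Higgs families that converge to $C$. We take for $\widehat C$ the curve obtained by gluing $\{f=0,\ |x|<r_0\}$ to $\mathbb P^1_s\setminus0$. It has a degree $n$ map to $\mathbb P^1_x$, totally ramified at $\infty$. Push the universal sheaf on $\Jb\times\widehat C$ forward to the disk, and choose frames as in Lemma \ref{lem:families}. Multiplication by $y$ gives a Higgs family $\UU$ over $\Jb$, independent of $R$, with characteristic polynomial $f$.

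\begin{proposition}\label{prop:Jac}
Fix $r\le r_0$. A Higgs family $A$ over $S$ on $D_r$ that converges to $C$ determines a homotopy class of maps $\alpha_A:S\to\Jb$ with the following properties.
\begin{enumerate}
\item It is compatible with isomorphisms and pullbacks, and $\alpha_\UU$ is the identity.
\item On a smaller disk, $A$ is joined to $\alpha_A^*\UU$ by a homotopy that converges to $C$.
\end{enumerate}
\end{proposition}

By (1), families joined by a homotopy that converges to $C$ have the same class $\alpha$.

\begin{proof}
\noindent{\bf Step 1.} We first reduce to a finite dimensional family of curves. Fix $r'<r$, and let $\OO$ be the Banach algebra of power series that converge absolutely on $D_{r'}$. The element $f_y$ of $\OO[y]/f$ divides the discriminant, which is a power of $x$ times a unit. So multiplication by $f_y$ is injective, with image of finite codimension. Let $B$ be a complement to this image, consisting of polynomials of degree less than $n$ in $y$.

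For $b\in B$ and $e\in\OO[y]$ of degree less than $n$, let $\chi(b,e)$ be the characteristic polynomial of $y+e$ acting on the free $\OO$-module $\OO[y]/(f+b)$. The derivative of $\chi$ at the origin is
\[
(b,e)\longmapsto b-(f_ye\bmod f),
\]
which is an isomorphism. So every monic polynomial of degree $n$ near $f$ is $\chi(b,e)$ for a unique small pair $(b,e)$, which depends continuously on it.

For small $(b,e)$, the first $n$ powers of $y+e$ form a basis of $\OO[y]/(f+b)$. Hence $y=(y+e)+Q(y+e)$ for a small polynomial $Q$ over $\OO$, depending continuously on $(b,e)$. If $A$ has characteristic polynomial $\chi(b,e)$, then $A+\tau Q(A)$, $0\le\tau\le1$, deforms it to a Higgs field with characteristic polynomial $f+b$. The intermediate characteristic polynomials depend only on $(b,e,\tau)$, and tend to $f$ as $(b,e)\to0$. This deformation is natural and fixes $\UU$. We may therefore assume that all characteristic polynomials have the form $f+b$.

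\medskip
\noindent{\bf Step 2.} Replace $B$ by a small ball. Over the annulus $r'/2<|x|<r'$, each curve $f+b=0$ is canonically identified with the same annulus $\mathbb A$ in the $s$-plane. Gluing in the outer part of $\mathbb P^1_s$ gives a flat projective family of curves $\widehat C_b$ with planar singularities and a section $\infty$. We have $\widehat C_0=\widehat C$. Each $\widehat C_b$ is reduced, and it is irreducible since it has a single branch over $\infty$.

Let $\mathcal J\to B$ be the relative compactified Jacobian. It is proper over $B$ and carries a universal sheaf. [Embed the curves using a multiple of $\infty$, and pull back the construction of \cite{AK} from the Hilbert scheme.] Thus $\UU$ extends over $\mathcal J$. Triangulating the analytic pair $(\mathcal J,\Jb)$ gives a deformation retraction of a neighborhood onto $\Jb$ that preserves arbitrarily small neighborhoods. By properness, each of these contains all fibers with $b$ sufficiently small.

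\medskip
\noindent{\bf Step 3.} A Higgs field with characteristic polynomial $f+b$ is a rank one torsion-free sheaf on the part of $\widehat C_b$ over $|x|<r'$. A trivialization of this sheaf on $\mathbb A$ extends it to $\widehat C_b$. Multiplying the trivialization by $s$ changes the degree by one. So the trivializations giving degree zero, taken modulo constants, form a torsor for the group of invertible holomorphic functions on $\mathbb A$ of winding number zero, modulo constants. The logarithm identifies this group with a vector space. Hence such trivializations can be chosen continuously over $S$, uniquely up to homotopy.

We obtain a map $\widetilde\alpha:S\to\mathcal J$. It is continuous, and $\widetilde\alpha^*\UU$ is isomorphic to a twist of $A$. [After twisting by a large multiple of $\infty$, the sections of the glued sheaf form the kernel of a surjective Fredholm \v Cech operator, which varies continuously. Locally on $S$ they have a continuous basis, and in the same way so do the relations among them. This lifts $\widetilde\alpha$ to a continuous map into a Quot scheme, and identifies our sheaves with the pullback of the universal quotient. The sheaves are simple, so these local identifications differ by scalars.]

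Since $b\to0$, the image of $\widetilde\alpha$ lies in any given neighborhood of $\Jb$ for large $R$. Let $\alpha_A$ be the composite of $\widetilde\alpha$ with the retraction. The deformation retraction supplies the homotopy in (2). The construction is natural. For $\UU$ we may use trivializations that extend over the outer part of $\widehat C$, and then $\widetilde\alpha$ is the identity. This proves (1).
\end{proof}

\section{Proofs of the main results}\label{sec:proofs}

In Section \ref{sec:equiv} we construct the homotopy equivalence. Section \ref{sec:hilb} recalls the perverse filtration, and Section \ref{sec:knot} gives the applications to knot homology.

\subsection{The homotopy equivalence}\label{sec:equiv}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Lemma \ref{lem:families}, $\UU$ underlies a harmonic family $h$ over $\Jb$. By Proposition \ref{prop:exist}, $h$ follows a gallery family $\sigma$ on some disk $D_\rho$. Choose numbers $L=L(R)\to\infty$ with $\nu(\sigma)\le L=o(R)$. Then $\sigma$ defines a map
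\[
\Phi:\Jb\to S_L.
\]

The space $S_L$ carries a tautological gallery family $\sigma'$, with $\nu(\sigma')=o(R)$ and $\Phi^*\sigma'=\sigma$ up to twist. [Over a gallery $F$, use the vector space $\operatorname{Hom}(F^1_1,\C^n)$. Scalars act trivially on it, so this bundle descends to $S_L$.] Let $h'$ be the harmonic extension of $M_{\sigma'}|_{\partial D_\rho}$. By Proposition \ref{prop:Dirichlet}, $h'$ follows $\sigma'$ and converges to $C$. Proposition \ref{prop:Jac}, applied on $D_{\rho/2}$, gives a map
\[
\Xi:S_L\to\Jb.
\]
We show that $\Phi$ and $\Xi$ are homotopy inverse for large $R$.

\medskip
\noindent{\bf The composite $\Xi\circ\Phi$.} On $\partial D_\rho$, join $h(x)$ to $M_\sigma(x)$ by the geodesic in $\NN$, and take harmonic extensions. This is a homotopy from $h$ to $\Phi^*h'$. Its boundary values stay within $o(R)$ of $M_\sigma$, so it converges to $C$ by Proposition \ref{prop:Dirichlet}. Proposition \ref{prop:Jac}(1) gives $\Xi\circ\Phi\simeq\alpha_\UU=\mathrm{id}$.

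\medskip
\noindent{\bf The composite $\Phi\circ\Xi$.} By Proposition \ref{prop:Jac}(2) and Lemma \ref{lem:families}(2), on a smaller disk there is a homotopy of harmonic families from $h'$ to $\Xi^*h$ that converges to $C$. By Proposition \ref{prop:exist} it follows a gallery family over $S_L\times[0,1]$. Its two ends also follow $\sigma'$ and $\Xi^*\sigma$ respectively. So by Proposition \ref{prop:unique}, the classifying maps of $\sigma'$ and $\Xi^*\sigma$ are homotopic. These maps are $\iota$ and $\iota\circ\Phi\circ\Xi$, where $\iota:S_L\to\Aug(\Lambda)$ is the homotopy equivalence of Lemma \ref{lem:retract}(2). Hence $\Phi\circ\Xi\simeq\mathrm{id}$.

\medskip
Thus $\iota\circ\Phi:\Jb\to\Aug(\Lambda)$ is a homotopy equivalence for all large $R$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:top}]
Choose $x$ so that $n$ is the multiplicity. Two germs with the same link have the same Puiseux characteristic. So their series $y(s)$ are joined by a path along which the difference of any two branches has constant order. As in the proof of Proposition \ref{prop:aug}, the varieties of galleries are equivariantly isomorphic. Now apply Theorem \ref{thm:main}.
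\end{proof}

\subsection{Hilbert schemes and the perverse filtration}\label{sec:hilb}

We normalize the perverse filtration so that $\gr^P_kH^j(\Jb)=0$ unless $0\le k\le\min(j,2\delta)$. We have $\Theta P_k\subset P_{k+2}$, and relative hard Lefschetz gives isomorphisms
\begin{equation}\label{eq:RHL}
\Theta^i:\gr^P_{\delta-i}H^j\longrightarrow\gr^P_{\delta+i}H^{j+2i}.
\end{equation}
Put $\Pi(q,t)=\sum\dim\gr^P_kH^j(\Jb)\,q^{2k}t^j$. The Macdonald formula of \cite{MY,MS} states that
\begin{equation}\label{eq:Mac}
\sum_\ell q^{2\ell}P_t(\widehat C^{[\ell]})=\frac{\Pi(q,t)}{(1-q^2)(1-q^2t^2)},
\end{equation}
where $\widehat C^{[\ell]}$ is the full Hilbert scheme of $\widehat C$. We need a punctual version for ordinary Betti numbers.

\begin{lemma}\label{lem:local}
We have $\Pi(q,t)=(1-q^2)\sum_\ell q^{2\ell}P_t(C^{[\ell]})$. In particular, $\dim H^2(\Jb)=1$.
\end{lemma}

\begin{proof}
Let $C^\circ=\widehat C\setminus\infty$. Subschemes containing $\infty$ form a divisor $\widehat C^{[\ell-1]}\subset\widehat C^{[\ell]}$. Near this divisor, $\widehat C^{[\ell]}$ is locally its product with a disk. So there is a Gysin sequence
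\[
\cdots\to H^{j-2}(\widehat C^{[\ell-1]})\to H^j(\widehat C^{[\ell]})\to H^j((C^\circ)^{[\ell]})\to\cdots.
\]
Rennemo \cite{Re} shows that $\bigoplus_\ell H_*(\widehat C^{[\ell]})$ is a free module over a polynomial ring in two variables, on which the dual of the first map acts as a partial derivative. So the first map is injective. By \eqref{eq:Mac},
\[
\sum_\ell q^{2\ell}P_t((C^\circ)^{[\ell]})=\Pi(q,t)/(1-q^2).
\]

The curve $C^\circ$ is homeomorphic to the $s$-plane. Consider the proper map $(C^\circ)^{[\ell]}\to\operatorname{Sym}^\ell\C$. Over the cycles of multiplicity exactly $k$ at $0$, it is a product with fiber $C^{[k]}$. So the direct image of $\Q$ is conic for the scaling action of $\R_{>0}$, and its global cohomology equals its stalk at the vertex \cite[Section 3.7]{KS}. That is, $H^*((C^\circ)^{[\ell]})=H^*(C^{[\ell]})$. This proves the formula.

Finally, $C^{[0]}$ and $C^{[1]}$ are points and $C^{[2]}=\mathbb P^1$. So $\Pi=1+q^4t^2+O(q^6)$. Only indices $k\le2$ contribute to $H^2$.
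\end{proof}

\subsection{Khovanov--Rozansky homology}\label{sec:knot}

We use two known results on the augmentation variety of a positive braid knot, which is the quotient of a braid variety by a free torus action.

\begin{itemize}
\item[(A1)] Its mixed Hodge structure is of Tate type. There is a class $\omega\in H^2(\Aug(\Lambda);\C)$ of type $(2,2)$ that induces isomorphisms
\[
\omega^i:\gr^W_{2\delta-2i}H^j\longrightarrow\gr^W_{2\delta+2i}H^{j+2i}.
\]
This is Mellit's curious Lefschetz theorem for braid varieties \cite{Me1}; see also \cite{LS,GLSS}.

\item[(A2)] In our grading conventions,
\[
\mathit{KR}_K(q,t)=\sum_{j,k}\dim\gr^W_{2k}H^j_c(\Aug(\Lambda))\,q^{2k-2\delta}t^{2\delta+2k-j}.
\]
This is due to Trinh \cite{Tr}, and for Richardson knots to Galashin and Lam \cite{GL}; see \cite[Section 4]{GKS}.
\end{itemize}

\begin{proof}[Proof of Theorem \ref{thm:KR}]
Poincar\'e duality and (A1) show that the three spaces
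\[
\gr^W_{2k}H^j_c,\qquad\gr^W_{4\delta-2k}H^{4\delta-j},\qquad\gr^W_{2k}H^{2\delta+2k-j}
\]
have the same dimension. With (A2) this gives the first equality.

Theorem \ref{thm:main} identifies the cohomology rings of $\Jb$ and $\Aug(\Lambda)$. Since $H^2$ is one-dimensional by Lemma \ref{lem:local}, the class $\Theta$ corresponds to a nonzero multiple of $\omega$. Deligne's splitting of the weight filtration is multiplicative, so multiplication by $\omega$ is homogeneous for both degree and weight. We may therefore choose its Jordan strings to be bihomogeneous. By (A1), a string $v,\omega v,\dots,\omega^iv$ begins in weight $2\delta-2i$. Its contribution to the middle expression in the theorem is then the corresponding term of \eqref{eq:L}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:ORS}]
By Theorem \ref{thm:KR} and Lemma \ref{lem:local}, identity \eqref{eq:ORS} says that $L_C=q^{-2\delta}\Pi$. This is equivalent to the stated equality of dimensions. At $q=1$ both sides equal $P_t(\Jb)$.

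By \eqref{eq:RHL}, the polynomial $q^{-2\delta}\Pi$ is given by formula \eqref{eq:L} for the operator $\gr^P\Theta$. So it suffices to show that $\Theta$ and $\gr^P\Theta$ have the same graded Jordan type. In case (2), the two opposite filtrations determine a splitting of $P$ for which $\Theta$ is homogeneous, and the two operators are conjugate.

In case (1) we use Maulik's theorem \cite{Mau}, which gives \eqref{eq:ORS} at $t=-1$. Since there is no odd cohomology, the identity also holds at $t=1$. Thus the two operators have the same ungraded Jordan type, and their $i$-th powers have the same total rank. In each degree $j$, the rank of $\Theta^i$ on $H^j$ is at least the rank of $(\gr^P\Theta)^i$ on $\gr^PH^j$. All of these inequalities must therefore be equalities. These ranks determine the graded Jordan type.
\end{proof}

\subsection{Closing remarks}

We have not shown that the equivalence of Theorem \ref{thm:main} carries the filtration $P_k$ itself to $W_{2k}$. Corollary \ref{cor:ORS} concerns only the associated graded spaces. Comparing the filtrations would seem to require a version of Section \ref{sec:core} for the deformations of $C$ as well as for $C$.

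The estimates of Section \ref{sec:core} use only Lemma \ref{lem:front} and the smoothness of $X$. The assumption that $C$ has one branch matters mainly for the freeness of the action in Proposition \ref{prop:aug} and for the properness of $\mathcal J$. For several branches, we expect an equivalence of the corresponding stacks. The higher $a$-degrees of the conjecture in \cite{ORS} are not treated here. They should correspond to harmonic maps with a tame singularity at the origin.

\end{document}
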